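# Visible representations are polar

Claude

*Autonomous unpublished manuscript*

**Abstract.** A representation of a complex reductive group is *visible* if its null cone contains finitely many orbits. We prove, without classification, that every visible representation is polar in the sense of Dadok and Kac. Hence every visible representation satisfies a Chevalley restriction theorem, and every visible representation of a connected group is cofree. This settles the visible case of Popov's conjecture. We also prove that the symplectic Chevalley morphism of Bulois, Lehn, Lehn and Terpereau is bijective for every visible representation.

## 1. Introduction

Let $G$ be a complex reductive group, not necessarily connected, with Lie algebra $\mathfrak g$. Let $V$ be a finite-dimensional rational representation of $G$. Write
$$\pi:V\to Y=V/\!\!/G,\qquad r=\dim Y,\qquad \mathcal N_G(V)=\pi^{-1}(\pi(0)).$$

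The representation is **visible** [Ka] if the null cone $\mathcal N_G(V)$ contains finitely many orbits. It is **cofree** if $\mathbb C[V]$ is a free $\mathbb C[V]^G$-module. It is **polar** [DK] if, for some $x$ with closed orbit, the subspace
$$\mathfrak c_x=\{z\in V:\mathfrak gz\subseteq\mathfrak gx\}$$
has dimension $r$. Such a subspace is called a *Cartan subspace*.

Dadok and Kac proved the following [DK, Theorems 2.9 and 2.10].

> **(DK)** If $\mathfrak c$ is a Cartan subspace of a polar representation, then $W=N_G(\mathfrak c)/Z_G(\mathfrak c)$ is finite, and restriction is an isomorphism $\mathbb C[V]^G\to\mathbb C[\mathfrak c]^W$. If $G$ is connected, then $W$ is generated by complex reflections and $\mathbb C[V]^G$ is a polynomial algebra.

Vinberg's $\theta$-representations, which include adjoint representations, are visible, polar and cofree. We ask whether visibility alone forces the other two properties.

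### Previous results

**Cofreeness.** Popov's conjecture, also called the Russian conjecture, says that if $G$ is connected and all fibres of $\pi$ have the same dimension, then $V$ is cofree [Po1], [PV, §8]. Visible representations satisfy this hypothesis. The conjecture has been proved for:

- irreducible representations of simple groups (Popov [Po1]);
- all representations of simple groups (Schwarz [Sch], Adamovich [Ad]);
- irreducible representations of semisimple groups (Littelmann [Li]);
- tori, and groups with two simple factors (Wehlau [We1], [We2]).

Apart from the torus case, these results rest on classifications. See [Pa, §4] for a recent discussion.

**Polarity.** For irreducible representations, polarity can be checked against Kac's classification of the visible ones [Ka]. Bulois proved that visible representations of tori are polar [Bu]. To my knowledge, neither polarity nor cofreeness was known for general visible representations. Visibility and polarity are imposed as separate hypotheses in [BLLT], [BNS] and [BFM].

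**Symplectic reduction.** Put
$$Z=\{(x,y)\in V\oplus V^*:y(\mathfrak gx)=0\},\qquad X=Z/\!\!/G,$$
both with their reduced structures. For polar $V$, Bulois, C. Lehn, M. Lehn and Terpereau construct a dual Cartan subspace $\mathfrak c^\vee\subset V^*$. They prove that inclusion induces a finite injective morphism
$$\rho:(\mathfrak c\oplus\mathfrak c^\vee)/W\longrightarrow X$$
[BLLT, Proposition 3.3]. They conjecture that $\rho$ is an isomorphism when $V$ is visible and polar, and they split the conjecture into two assertions:

1. $\rho$ is bijective.
2. The image of $\rho$ is normal.

The conjecture is known for adjoint representations (Richardson, Hunziker, Joseph), symmetric spaces (Panyushev, Tevelev), and $\theta$-representations coming from quivers (Crawley-Boevey); see [BLLT, §1]. It is proved in [BLLT] for visible polar representations having a closed orbit with finite stabilizer, and for $\theta$-representations with $r\le1$. It is proved for tori in [Bu].

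### New results

**Theorem A.** *Every visible representation of a complex reductive group is polar.*

**Corollary B.** *Let $V$ be visible. Then restriction gives $\mathbb C[V]^G\cong\mathbb C[\mathfrak c]^W$ for a Cartan subspace $\mathfrak c$ with finite Weyl group $W$. If $G$ is connected, then $W$ is a complex reflection group, $\mathbb C[V]^G$ is a polynomial algebra, and $V$ is cofree.*

**Theorem C.** *For every visible representation, $\rho$ is bijective. Hence $X$ is irreducible of dimension $2r$, and $\rho$ is its normalization. If $r\le1$, then $\rho$ is an isomorphism.*

There is no assumption on irreducibility, on the number of simple factors, or on generic orbits and stabilizers.

Theorem C proves assertion (1) in full. We do not prove assertion (2) for general $r\ge2$. We also do not prove Popov's conjecture for representations that are not visible.

### Method

Visibility is inherited by invariant subvarieties, so no family of orbits has parameters that the invariants fail to detect; compare Popov's theorem on the modality of visible actions [Po2, §2]. In particular, a linear subspace of the null cone is generically tangent to a single orbit.

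We combine this with the quaternionic symmetry of the moment map equations, familiar from hyperkähler quotients [HKLR]. The result is that $X$ is finite over $V/\!\!/G\times V^*/\!\!/G$ (§3). This finiteness forces the tangent spaces of generic closed orbits to be conjugate, which produces a Cartan subspace (§§4–5). Theorem C is proved in §6.

## 2. Preliminaries

Fix a maximal compact subgroup $K\subset G$, with Lie algebra $\mathfrak k$. Fix a $K$-invariant Hermitian inner product $\langle\ ,\ \rangle$ on $V$, linear in the first variable. Let $\eta\mapsto\eta^*$ be the antilinear map of $\mathfrak g$ that equals $-1$ on $\mathfrak k$. Then $\eta^*$ acts as the adjoint of $\eta$.

For a subspace $E\subset V$, let $E^\perp\subset V$ be its orthogonal complement and $E^\circ\subset V^*$ its annihilator.

Put $z^\flat=\langle\,\cdot\,,z\rangle\in V^*$. The map $\flat$ is an antilinear $K$-equivariant bijection, and
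$$\eta z^\flat=-(\eta^*z)^\flat .$$
Give $V^*$ the inner product $\langle z^\flat,w^\flat\rangle=\langle w,z\rangle$. The rule $f\mapsto\overline{f\circ\flat}$ identifies $\mathbb C[V^*]^G$ antilinearly with $\mathbb C[V]^G$. Thus $Y'=V^*/\!\!/G$ also has dimension $r$.

Call $x$ **minimal** if $\langle\mathfrak gx,x\rangle=0$. Call it **stable** if its orbit is closed and its stabilizer is finite. We use the following standard facts; see [PV, §§4–6].

**(F1) Quotients.** The variety $Y$ is normal and irreducible. Each fibre of an affine quotient contains exactly one closed orbit. Invariant regular functions on a closed invariant subvariety extend to invariants of the ambient affine variety. The set $V^s$ of stable vectors is the full preimage of an open subset of $Y$. If $V^s\ne\varnothing$, then $r=\dim V-\dim G$.

**(F2) Finiteness.** A graded morphism of affine cones is finite if the fibre over the vertex is the vertex. In particular, if a subspace $E\subset V$ meets the null cone only in $0$, then $E\to Y$ is finite. In that case $\dim E\le r$, and $E\to Y$ is surjective if $\dim E=r$.

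**(F3) Kempf–Ness [KN].** An orbit is closed if and only if it contains a minimal vector. The minimal vectors in a closed orbit form one $K$-orbit. If $x$ is minimal, then $G_x$ is the complexification of $K_x$.

For minimal $x$, put $H=G_x$ and $N=(\mathfrak gx)^\perp$. Let $U$ be the orthogonal complement of $N^H$ in $N$. We obtain an orthogonal decomposition into $H$-modules
$$V=\mathfrak gx\oplus N^H\oplus U. \tag{2.1}$$

**(F4) Luna's slice theorem [Lu].** The map $G\times^HN\to V$, $[g,n]\mapsto g(x+n)$, induces a map $N/\!\!/H\to Y$ that is étale at the vertex. Over a neighbourhood of the vertex, the first map is the base change of the second. The following are standard consequences.

- We have $\dim N/\!\!/H=r$ and $G\times^H\mathcal N_H(N)\cong\pi^{-1}(\pi(x))$.
- For small $n\in N$, the vector $x+n$ is stable for $G$ if and only if $n$ is stable for $H$.
- The variety $Y$ has a finite stratification by irreducible locally closed subsets, and the stratum through $\pi(x)$ has dimension $\dim N^H$.

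**(F5)** If $V$ is visible, then every fibre of $\pi$ contains finitely many orbits [PV, Corollary 3 of Proposition 5.1].

The next lemma is contained in [DK, §2].

**Lemma 2.1.** *If $x$ is minimal, then $\mathfrak c_x\subseteq(\mathfrak gx)^\perp$, every vector of $\mathfrak c_x$ is minimal, and $\dim\mathfrak c_x\le r$.*

*Proof.* Let $z\in\mathfrak c_x$ and $\eta\in\mathfrak g$. Then $\langle\eta x,z\rangle=\langle x,\eta^*z\rangle=0$, because $\eta^*z\in\mathfrak gx$. So $z$ is orthogonal to $\mathfrak gx$, and hence to $\mathfrak gz$. By (F3), $\mathfrak c_x$ meets the null cone only in $0$. Now apply (F2). ∎

We need three hereditary properties of visibility.

**Lemma 2.2.** *Let $V$ be visible.*

(a) *If $E\subseteq\mathcal N_G(V)$ is a linear subspace, then $E\subseteq\mathfrak gv$ for all $v$ in a dense open subset of $E$.*

(b) *Every slice representation $(H,N)$ is visible.*

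(c) *If $H\subset G$ is reductive, then the representation of $N_G(H)/H$ on $V^H$ is visible.*

*Proof.* (a) One of the finitely many orbits in the null cone, say $O$, meets $E$ in a dense open subset. For $v\in O\cap E$ we have $E\subseteq T_vO=\mathfrak gv$.

(b) This follows from (F4) and (F5).

(c) The group $N_G(H)$ is reductive, with Lie algebra $\mathfrak h+\mathfrak g^H$; see [LR]. Its null cone in $V^H$ lies in $\mathcal N_G(V)$. So it suffices to show that each $G$-orbit $O$ meets $V^H$ in finitely many $N_G(H)$-orbits.

We use Richardson's tangent space argument [Ri]. For $v\in O\cap V^H$, reductivity of $H$ gives
$$T_v(O\cap V^H)\subseteq(\mathfrak gv)^H=\mathfrak g^Hv .$$
Hence every $N_G(H)$-orbit in $O\cap V^H$ is open in $O\cap V^H$, and there are finitely many of them. ∎

## 3. A finiteness theorem

The two projections of $V\oplus V^*$ induce a morphism $q:X\to Y\times Y'$.

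**Theorem 3.1.** *If $V$ is visible, then $q$ is finite.*

*Proof.* We have $\langle\eta z^\flat,z^\flat\rangle=-\langle\eta z,z\rangle$. Therefore $(x,z^\flat)$ is a minimal vector lying in $Z$ if and only if
$$\langle\eta x,z\rangle=0,\qquad \langle\eta x,x\rangle=\langle\eta z,z\rangle\qquad\text{for all }\eta\in\mathfrak g. \tag{3.1}$$
The first condition, applied to $\eta^*$, also gives $\langle\eta z,x\rangle=0$.

Let $o$ be the vertex of $X$, and let $F$ be the fibre of $q$ through $o$. By (F2) it suffices to prove that $F=\{o\}$. Suppose not.

*Step 1: a special point of $F$.* The torus $\mathbb T=(\mathbb C^*)^2$ scales $V$ and $V^*$ separately. It acts on $X$ and preserves $F$. By Borel's fixed point theorem, it fixes a point of $\operatorname{Proj}\mathbb C[F]$, formed using total degree. So there is a point $p\in F\setminus\{o\}$ whose stabilizer $\mathbb T_p$ has dimension one.

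Choose a bihomogeneous invariant $f$ of bidegree $(a,b)\neq(0,0)$ with $f(p)\ne0$. Nonconstant homogeneous invariants of $V$ alone, or of $V^*$ alone, vanish on $F$. Hence $a>0$ and $b>0$.

The group $\mathbb T_p$ lies in the one-dimensional group $\{(s,t):s^at^b=1\}$, so it contains the identity component of that group. Thus
$$(u^b,u^{-a})\cdot p=p\qquad\text{for all }u\in\mathbb C^*.$$

*Step 2: a subspace of the null cone.* By (F1) and (F3), $p$ is represented by a nonzero pair $(x,z^\flat)$ satisfying (3.1). For real $\theta$, the pair
$$(e^{ib\theta}x,\ e^{-ia\theta}z^\flat)=(e^{ib\theta}x,\ (e^{ia\theta}z)^\flat)$$
also satisfies (3.1) and represents $p$. By (F1) and (F3), it lies in the compact submanifold $K\cdot(x,z^\flat)$. Differentiating at $\theta=0$, we find $\xi\in\mathfrak k$ with
$$\xi x=ibx,\qquad \xi z=iaz.$$
The element $\exp(ti\xi)\in G$ multiplies $x$ by $e^{-bt}$ and $z$ by $e^{-at}$. Letting $t\to+\infty$ shows that
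$$E:=\mathbb Cx+\mathbb Cz\subseteq\mathcal N_G(V).$$

*Step 3: rotation.* For real $t$ and all $\eta\in\mathfrak g$, the equations (3.1) give
$$\langle\eta(x+tz),\,z-tx\rangle=\langle\eta x,z\rangle+t\bigl(\langle\eta z,z\rangle-\langle\eta x,x\rangle\bigr)-t^2\langle\eta z,x\rangle=0.$$
So $z-tx$ is orthogonal to $\mathfrak g(x+tz)$.

The map $(s,t)\mapsto s(x+tz)$ from $\mathbb C^2$ to $E$ is dominant. By Lemma 2.2(a), $E\subseteq\mathfrak g(x+tz)$ for all but finitely many $t$. For each such real $t$, the vector $z-tx\in E$ is orthogonal to itself. Thus $z=tx$ for infinitely many $t$. This forces $x=z=0$, a contradiction. ∎

**Corollary 3.2.** *Let $V$ be visible, let $Gx$ be closed, and put $H=G_x$. Then*
$$(\mathfrak gx)^\circ\cap\mathcal N_G(V^*)\subseteq\mathcal N_H(V^*).$$

*Proof.* Let $y$ belong to the left side. The points $(x,ty)$, $t\in\mathbb C$, lie in $Z$, and their images in $X$ lie in one fibre of $q$. That fibre is finite and $\mathbb C$ is connected, so these images coincide. Hence no $G$-invariant separates $(x,y)$ from $(x,0)$.

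Let $f\in\mathbb C[V^*]^H$. The formula $(gx,w)\mapsto f(g^{-1}w)$ defines a $G$-invariant regular function on the closed subvariety $Gx\times V^*$. It extends to an invariant on $V\oplus V^*$. Therefore $f(y)=f(0)$. ∎

## 4. Representations with a stable vector

**Proposition 4.1.** *Let $V$ be visible, and let $x_0$ be a stable minimal vector. Then $\mathfrak c_{x_0}=(\mathfrak gx_0)^\perp$.*

*Proof.* Here $r=\dim V-\dim G=\dim(\mathfrak gx_0)^\perp$. By Lemma 2.1, it suffices to show that $\dim\mathfrak c_{x_0}\ge r$. We may assume $r\ge1$.

*Step 1: an affine variety of subspaces.* Put
$$\Omega=\{L\in\operatorname{Gr}(r,V^*):L\cap\mathcal N_G(V^*)=\{0\}\}.$$
Choose a homogeneous system of parameters $h_1,\dots,h_r$ of $\mathbb C[V^*]^G$. Its zero set is $\mathcal N_G(V^*)$. The resultant of $h_1|_L,\dots,h_r|_L$ is a section of a positive power of the Plücker line bundle, and $\Omega$ is its nonvanishing locus. So $\Omega$ is affine.

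Every $L\in\Omega$ has finite stabilizer in $G$. Indeed, $L\to Y'$ is finite and surjective by (F2). The identity component of the stabilizer of $L$ preserves the finite fibres of this map, so it fixes $L$ pointwise. The vector $x_0^\flat$ is minimal with finite stabilizer, so it is stable. By surjectivity and (F1), $L$ contains a stable vector. Hence that identity component is trivial.

All $G$-orbits in $\Omega$ therefore have dimension $\dim G$. So they are all closed, and $\mathbb C[\Omega]^G$ separates them.

*Step 2: the Gauss map.* Define
$$\gamma:V^s\to\operatorname{Gr}(r,V^*),\qquad\gamma(x)=(\mathfrak gx)^\circ.$$
This morphism is $G$-equivariant and is invariant under scaling of $x$. Its image lies in $\Omega$ by Corollary 3.2, since the null cone of a finite group is $\{0\}$.

Let $\phi\in\mathbb C[\Omega]^G$. Then $\phi\circ\gamma=\bar\phi\circ\pi$ for a regular function $\bar\phi$ on the open set $\pi(V^s)\subseteq Y$.

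*Step 3: $\bar\phi$ is regular on $Y$.* Suppose not. Since $Y$ is normal, $\bar\phi$ has a pole along some prime divisor $D$. Choose a general point $p\in D$. Then $1/\bar\phi$ is regular at $p$ and vanishes there. Moreover, the Luna stratum through $p$ has dimension at least $r-1$.

Let $x$ be a minimal vector over $p$, and use the notation (2.1). We have $\dim N^H\ge r-1$. The group $H$ is infinite, because $p\notin\pi(V^s)$.

Since $V^s$ is dense in $V$, (F4) shows that $N$ contains a stable vector for $H$. Its component in $U$ is also stable. By (F3), we can therefore choose $v\in U$ that is both stable and minimal for $H$. It is nonzero because $H$ is infinite.

The orthogonal sum $\mathfrak hv\oplus\mathbb Cv\subseteq U$ has dimension $\dim H+1$. On the other hand,
$$\dim U=\dim N-\dim N^H\le(r+\dim H)-(r-1)=\dim H+1.$$
So we have an orthogonal decomposition
$$V=\mathfrak gx\oplus\mathfrak hv\oplus N^H\oplus\mathbb Cv.$$

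By (F4), $x+tv\in V^s$ for small $t\ne0$. Write $\mathfrak g=\mathfrak m\oplus\mathfrak h$ as vector spaces. For $t\neq0$, the space $\mathfrak g(x+tv)$ is the image of
$$\mathfrak m\oplus\mathfrak h\to V,\qquad(\eta,\xi)\mapsto\eta(x+tv)+\xi v.$$
At $t=0$ this linear map is injective, with image $\mathfrak gx\oplus\mathfrak hv$. Hence, in the Grassmannian,
$$\lim_{t\to0}\gamma(x+tv)=L_0:=(\mathfrak gx\oplus\mathfrak hv)^\circ=(N^H\oplus\mathbb Cv)^\flat .$$

Every vector of $L_0$ is minimal for $H$, so $L_0\cap\mathcal N_H(V^*)=\{0\}$. Also $L_0\subseteq(\mathfrak gx)^\circ$. Corollary 3.2 now shows that $L_0\in\Omega$.

It follows that $\bar\phi(\pi(x+tv))$ tends to the finite value $\phi(L_0)$ as $t\to0$. But $\pi(x+tv)\to p$, and $1/\bar\phi$ is regular and zero at $p$. This is a contradiction.

*Step 4: conclusion.* By Step 3, $\phi\circ\gamma$ extends to a polynomial on $V$. This polynomial is invariant under scaling, so it is constant. This holds for every $\phi\in\mathbb C[\Omega]^G$. By Step 1, $\gamma(V^s)$ is a single orbit, of dimension $\dim G$.

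Every nonempty fibre of $\gamma$ therefore has dimension at least $\dim V-\dim G=r$. The fibre through $x_0$ consists of vectors $z$ with $\mathfrak gz=\mathfrak gx_0$, so it lies in $\mathfrak c_{x_0}$. Thus $\dim\mathfrak c_{x_0}\ge r$. ∎

## 5. Proofs of Theorem A and Corollary B

Let $V$ be any visible representation. Choose a minimal vector $x$ over the dense Luna stratum. In (2.1), put $T=\mathfrak gx$ and $\mathfrak c=N^H$, so that
$$V=T\oplus\mathfrak c\oplus U,\qquad x\in\mathfrak c,\qquad\dim\mathfrak c=r.$$
Since $N/\!\!/H=\mathfrak c\times U/\!\!/H$ has dimension $r$, we have
$$\mathbb C[U]^H=\mathbb C. \tag{5.1}$$

We show that $\mathfrak g\mathfrak c\subseteq T$. The first lemma removes the $\mathfrak c$-component, using the reduction of Luna and Richardson [LR]. The second removes the $U$-component.

**Lemma 5.1.** *We have $\langle\eta z,w\rangle=0$ for all $\eta\in\mathfrak g$ and $z,w\in\mathfrak c$.*

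*Proof.* Let $G'=N_G(H)/H$ act on $V^H$. This representation is visible by Lemma 2.2(c), and the Lie algebra of $G'$ acts through $\mathfrak g^H$.

By (F3), the Cartan involution of $G$ defined by $K$ preserves $H$. So it preserves $N_G(H)$. Consequently the inner product on $V^H$ is invariant under a maximal compact subgroup of $G'$.

For $G'$, the vector $x$ is minimal and has trivial stabilizer, so it is stable. We have the orthogonal decomposition
$$V^H=(\mathfrak gx)^H\oplus\mathfrak c=\mathfrak g^Hx\oplus\mathfrak c.$$
Proposition 4.1, applied to $(G',V^H)$, gives $\mathfrak g^H\mathfrak c\subseteq\mathfrak g^Hx$. In particular $\mathfrak g^H\mathfrak c\perp\mathfrak c$.

For arbitrary $\eta\in\mathfrak g$, let $\eta_0\in\mathfrak g^H$ be its average over $K_x$. Since $K_x$ fixes $z$ and $w$, we get $\langle\eta z,w\rangle=\langle\eta_0z,w\rangle=0$. ∎

**Lemma 5.2.** *We have $\mathfrak gz\subseteq T$ for every $z\in\mathfrak c$.*

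*Proof.* Fix $z\in\mathfrak c$. We have $\mathfrak hz=0$, and $\mathfrak gz\subseteq T\oplus U$ by Lemma 5.1. So there are linear maps $A:T\to T$ and $C:T\to U$ defined by
$$\eta z=A(\eta x)+C(\eta x)\qquad(\eta\in\mathfrak g).$$
We must show that $C=0$.

Since $\mathfrak h^*=\mathfrak h$, the formula $J(\eta x)=\eta^*x$ defines an antilinear involution of $T$. The maps $A$, $C$, $J$ and the Hermitian adjoints $A^*$, $C^*$ all commute with $K_x$.

For $u,w\in\mathfrak c$ and $\xi,\eta\in\mathfrak g$, Lemma 5.1 gives $\langle[\eta^*,\xi]u,w\rangle=0$. Equivalently,
$$\langle\xi u,\eta w\rangle=\langle\eta^*u,\xi^*w\rangle. \tag{5.2}$$
We use three cases of this identity. Let $s,t\in T$.

Taking $u=w=x$ gives
$$\langle s,t\rangle=\langle Jt,Js\rangle. \tag{5.3}$$
Taking $u=z$ and $w=x$ gives $\langle As,t\rangle=\langle AJt,Js\rangle$. By (5.3) the right side equals $\langle s,JAJt\rangle$, so
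$$A^*=JAJ. \tag{5.4}$$
Taking $u=w=z$ and $\eta=\xi$ gives $\|As\|^2+\|Cs\|^2=\|AJs\|^2+\|CJs\|^2$. By (5.3) and (5.4), this becomes
$$\|As\|^2+\|Cs\|^2=\|A^*s\|^2+\|CJs\|^2. \tag{5.5}$$

Define $\beta(s,t)=\langle s,Jt\rangle$. This is a $K_x$-invariant complex bilinear form on $T$. It is symmetric by (5.3). By (5.4), it satisfies $\beta(A^*s,t)=\beta(s,A^*t)$.

For each $k\ge0$, the form
$$(u,u')\mapsto\beta\bigl((A^*)^kC^*u,\ C^*u'\bigr)$$
on $U$ is therefore symmetric, complex bilinear and $K_x$-invariant. It is then $H$-invariant, so it vanishes by (5.1). Consequently $\beta$ vanishes identically on the subspace
$$S=\sum_{k\ge0}(A^*)^kC^*U\subseteq T.$$
This says that $JS\subseteq S^\perp$, where the complement is taken in $T$. Since $S\supseteq\operatorname{im}C^*$, the map $C$ vanishes on $S^\perp$. In particular $CJS=0$.

Let $s_1,\dots,s_m$ be an orthonormal basis of $S$. Summing (5.5) over this basis gives
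$$\sum_i\|As_i\|^2+\sum_i\|Cs_i\|^2=\sum_i\|A^*s_i\|^2 .$$
Because $A^*S\subseteq S$, Bessel's inequality gives
$$\sum_i\|A^*s_i\|^2=\sum_{i,j}|\langle A^*s_i,s_j\rangle|^2=\sum_{i,j}|\langle s_i,As_j\rangle|^2\le\sum_j\|As_j\|^2.$$
Hence $C$ vanishes on $S$. It also vanishes on $S^\perp$, so $C=0$. ∎

**Proof of Theorem A.** Lemma 5.2 says that $\mathfrak c\subseteq\mathfrak c_x$. We have $\dim\mathfrak c=r$, and $\dim\mathfrak c_x\le r$ by Lemma 2.1. So $\mathfrak c_x=\mathfrak c$ has dimension $r$. The orbit of $x$ is closed, so $V$ is polar. ∎

**Proof of Corollary B.** Everything except cofreeness follows from Theorem A and (DK).

Let $G$ be connected, and let $d$ be the maximal dimension of an orbit. A general fibre of $\pi$ has dimension $\dim V-r$ and contains an orbit of dimension $d$. So $d\le\dim V-r$. The null cone is a finite union of orbits, so it has codimension at least $r$.

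The null cone is the zero set of the $r$ homogeneous generators of the polynomial algebra $\mathbb C[V]^G$. These generators therefore form a regular sequence in $\mathbb C[V]$. Hence $\mathbb C[V]$ is free over $\mathbb C[V]^G$. ∎

The theorem also applies to visible actions on affine varieties, as defined in [Po2].

**Corollary 5.3.** *Let a reductive group $G$ act on a smooth affine variety $M$. Suppose that every fibre of $M\to M/\!\!/G$ contains finitely many orbits. Then $M/\!\!/G$ has only finite quotient singularities. It is smooth at every point whose closed orbit has connected stabilizer.*

*Proof.* By Luna's theorem, $M/\!\!/G$ is étale locally isomorphic to $N/\!\!/H$, where $(H,N)$ is the slice representation at a closed orbit. The corresponding fibre is $G\times^H\mathcal N_H(N)$, so $(H,N)$ is visible. Apply Corollary B. ∎

## 6. Proof of Theorem C

Keep the Cartan subspace $\mathfrak c$ of §5. It satisfies $\mathfrak g\mathfrak c\perp\mathfrak c$, and the dual Cartan subspace of [BLLT, §3] is $\mathfrak c^\vee=\mathfrak c^\flat$. Since $\rho$ is finite and injective, the main point is surjectivity.

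As in Popov's description of packets [Po2, §3], we write a vector as an element of $\mathfrak c$ plus a nilpotent vector for its stabilizer. A Luna slice takes the place of the centralizer in a graded Lie algebra.

Let $(v,y)\in Z$. By (F2), the map $\mathfrak c\to Y$ is surjective. Choose $x\in\mathfrak c$ with $\pi(x)=\pi(v)$. This vector is minimal, but it need not lie over the dense stratum. Put $H=G_x$ and $N=(\mathfrak gx)^\perp$. Then $\mathfrak c\subseteq N$. By (F4), after acting on $(v,y)$ by $G$ we may assume that
$$v=x+n_0,\qquad n_0\in\mathcal N_H(N).$$

Let $Z_N$, $X_N$ and $q_N$ be the analogues of $Z$, $X$ and $q$ for $(H,N)$. Put
$$Z'=\{(n,w)\in Z_N:n\in\mathcal N_H(N)\}.$$
This is a closed $H$-invariant subvariety of $Z_N$.

*Step 1: comparison with the slice.* Choose an $H$-invariant complement $\mathfrak m$ to $\mathfrak h$ in $\mathfrak g$. Consider the set of $n\in N$ for which
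$$\mathfrak m\oplus N\to V,\qquad(\eta,n')\mapsto\eta(x+n)+n'$$
is an isomorphism. This set is open and $H$-invariant, and it contains $0$. So it contains $\mathcal N_H(N)$.

For $(n,w)\in Z'$, let $\widetilde w\in V^*$ be the functional that equals $w$ on $N$ and vanishes on $\mathfrak m(x+n)$. Since
$$\mathfrak g(x+n)=\mathfrak m(x+n)+\mathfrak hn,$$
we obtain an $H$-equivariant morphism
$$\psi:Z'\to Z,\qquad\psi(n,w)=(x+n,\widetilde w).$$
With $w_0=y|_N$, we have $(n_0,w_0)\in Z'$ and $\psi(n_0,w_0)=(v,y)$.

The composite $Z'\to Z\to X$ is $H$-invariant. By (F1), two points of $Z'$ with the same image in $X_N$ therefore have the same image in $X$.

*Step 2: removing the nilpotent part.* The representation $(H,N)$ is visible by Lemma 2.2(b). So $q_N$ is finite by Theorem 3.1. The points $(tn_0,w_0)$, $t\in\mathbb C$, lie in $Z'$ and map into one fibre of $q_N$. Hence $(n_0,w_0)$ and $(0,w_0)$ have the same image in $X_N$.

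*Step 3: moving into $\mathfrak c^\vee$.* The subspace $\{z^\flat|_N:z\in\mathfrak c\}$ of $N^*$ consists of minimal vectors for $H$. Its dimension is $r=\dim N^*/\!\!/H$. By (F2), it maps onto $N^*/\!\!/H$.

So there is $z\in\mathfrak c$ such that $(0,w_0)$ and $(0,z^\flat|_N)$ have the same image in $X_N$. Since $z^\flat$ vanishes on $\mathfrak gx$, we have
$$\psi(0,z^\flat|_N)=(x,z^\flat)\in\mathfrak c\oplus\mathfrak c^\vee.$$

By Steps 1–3, $(v,y)$ and $(x,z^\flat)$ have the same image in $X$. This proves that $\rho$ is surjective.

Thus $\rho$ is a finite bijective morphism from a normal irreducible variety of dimension $2r$ onto the reduced variety $X$. In characteristic zero it is birational, so it is the normalization of $X$.

If $r=0$, both varieties are points. If $r=1$, then $\rho$ is a closed immersion by [BLLT, Proposition 3.4], so it is an isomorphism. ∎
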